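\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ts}{\tilde\sigma}

\begin{document}

\title{Finite time blow-up for the Vlasov-Maxwell-Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite time singularities for the two-species
Vlasov-Maxwell-Boltzmann system with hard-sphere collisions in $\R^3$.
The initial distributions are Schwartz functions, the initial field
lies in every Sobolev space, and both are arbitrarily small. The
solution is unique and smooth up to a time at which the gradient of the
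magnetic field becomes unbounded at the origin, while the distributions
stay Lipschitz and small. The singularity is made by a sequence of
faint, fast beams, which weak vacuum waves flatten and bend until their
Cherenkov radiation comes to a focus.
\end{abstract}
\maketitle

\section{Introduction and Formulation}

Let $F_+(t,x,v)\ge0$ and $F_-(t,x,v)\ge0$ be the densities of ions and
electrons at position $x\in\R^3$ and velocity $v\in\R^3$. With the
normalization of \cite{J}, the Vlasov-Maxwell-Boltzmann system is
\begin{equation}\label{vmb}
\begin{split}
&\partial_tF_\pm+v\cdot\nabla_xF_\pm\pm(E+v\times B)\cdot\nabla_vF_\pm
=Q(F_\pm,F_++F_-),\\
&\partial_tE-\nabla\times B=-j[F],\qquad \nabla\cdot E=\rho[F],\\
&\partial_tB+\nabla\times E=0,\qquad\qquad\ \nabla\cdot B=0.
\end{split}
\end{equation}
Here $(\rho,j)[F]=\int(1,v)(F_+-F_-)\,dv$, and $Q$ is the hard-sphere
operator
\[
Q(f,g)=\int_{\R^3\times S^2}|(v-v_*)\cdot\omega|\,
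\{f(v')g(v_*')-f(v)g(v_*)\}\,dv_*d\omega,
\]
with $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$. Global
smooth solutions are known near a Maxwellian, and the diffusive
expansion of \cite{J} is built in that regime. We ask whether smooth
solutions of \eqref{vmb} remain smooth in general.

We write $F=(F_+,F_-)$, $U=(E,B)$ and $\cL[U]=\pm(E+v\times B)$, where
the sign is that of the species acted upon. We also split the collision
term into gain and loss:
\[
\cQ(F,G)_\pm=Q(F_\pm,G_++G_-)=\cQ^+(F,G)_\pm-\nu[G]F_\pm .
\]
With $\la v\ra=(1+|v|^2)^{1/2}$, we use the norms
\begin{align*}
|||(F,U)|||_N&=\sum_{|\alpha|\le N}
\|\la x\ra^N\la v\ra^N\partial^\alpha_{x,v}F\|_{L^\infty}+\|U\|_{H^N},\\
\|(F,U)\|_*&=\sum_{|\alpha|\le 1}
\|\la x\ra^3\la v\ra^{20}\partial^\alpha_{x,v}F\|_{L^\infty}+\|U\|_{H^2}.
\end{align*}

\medskip
\textbf{Definition 1 (Smooth and Localized Solutions) }\textit{A
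solution is smooth if $F\ge0$ is $C^1$ in time with values in the
Schwartz space $\mathcal S(\R^6)$, and $U$ is $C^1$ in time with values
in $H^\infty(\R^3)=\bigcap_NH^N$. A smooth solution on $[0,T]$ is
localized if its data have compact support, each derivative of $F$ is
bounded by some $Ce^{-c(|x|^2+|v|^2)}$, and each derivative of $U$ by
some $Ce^{-c|x|^2}$.}

\medskip
\textbf{Definition 2 (Dilute Solutions) }\textit{A solution is dilute if
\[
\sup_{t,x,v}\ \la x\ra^3\la v\ra^{20}|F|<\eta_0,
\]
where $\eta_0>0$ is an absolute constant fixed in Lemma \ref{energy}.}

\medskip
We use the following standard local theory. Data in $C_c^\infty$ which
satisfy $F\ge0$ and the two divergence constraints launch a localized
solution. It continues past $t^*$ as a localized solution if, for some
$c>0$,
\begin{equation}\label{cont}
\sup_{t<t^*}\big\{\|e^{c|v|^2}F\|_{H^3\cap W^{1,\infty}}+\|U\|_{H^3}\big\}<\infty .
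\end{equation}
This follows from the usual iteration and energy estimates, as in
\cite{As} for the collisionless system, with the weight
$\exp\{c'e^{-Ct}(|x|^2+|v|^2)\}$. The Lorentz force and the collision
frequency grow only linearly in $v$, and the time derivative of the
weight absorbs this growth. Given \eqref{cont}, the estimate at each
higher order is linear in the highest norm. The decay of $U$ comes from
the finite speed of propagation for the Maxwell equations.

\section{Main Results}

Our main result is that global regularity fails for \eqref{vmb}, however
small the data may be.

\begin{thm}\label{main}
Let $T_0>0$, $N\ge1$ and $\eta>0$. There exist $T\in(T_0,T_0+\eta)$ and
a smooth solution $(F,E,B)$ of \eqref{vmb} on $[0,T)$ with
\begin{equation}\label{small}
|||(F,U)(0)|||_N\le\eta,\qquad \sup_{t<T}\|(F,U)(t)\|_*\le\eta,
\end{equation}
such that, for some $T_n\uparrow T$ and $x_n\to0$,
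\begin{equation}\label{blow}
|\nabla B(T_n,x_n)|\longrightarrow\infty .
\end{equation}
It is the only smooth solution with these data. In particular, the data
have no global smooth solution. Moreover
$|\partial^\alpha U(0,x)|\le C_{\alpha,a}\la x\ra^{-a}$ for every
$\alpha$ and every $a<1$.
\end{thm}

The singularity can also be placed on top of any dilute localized
solution.

\begin{thm}\label{dense}
Let $(F^0,U^0)$ be a dilute localized solution on $[0,T_0]$, and let
$N\ge1$, $\eta>0$. There exist $T\in(T_0,T_0+\eta)$ and a smooth
solution on $[0,T)$, unique for its data, which satisfies \eqref{blow}
and
\[
\sup_{t\le T_0}|||(F-F^0,U-U^0)(t)|||_N\le\eta .
\]
\end{thm}

Both theorems are obtained by iterating the following statement.

\begin{prop}\label{step}
Let $(F^0,U^0)$ be a dilute localized solution on $[0,T]$. Let
$0<T_0<T$, $N\ge1$ and $\eta>0$. There is a localized solution $(F,U)$
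on $[0,T]$ such that
\begin{gather}
\sup_{t\le T_0}|||(F-F^0,U-U^0)|||_N+\sum_{|\alpha|\le N}
\|\la x\ra^{1-\frac1N}\partial^\alpha(U-U^0)(0)\|_{L^\infty}\le\eta,\label{sa}\\
\sup_{t\le T}\|(F-F^0,U-U^0)\|_*\le\eta,\label{sb}\\
\sup_{|x|\le\eta}|\nabla B(T,x)|\ge1/\eta.\label{sc}
\end{gather}
\end{prop}

We remark that by \eqref{small} the mass, momentum and energy densities,
their gradients, and the field itself remain small up to the singular
time. So no bound on these quantities is a continuation criterion in
this class. If $Q$ is multiplied by a nonnegative constant, only
$\eta_0$ changes. Hence the theorems hold for the diffusively scaled
system of \cite{J}, posed in $\R^3$, at every fixed Knudsen number.

The construction needs the whole space and a plasma which is dilute at
infinity. Our distributions decay faster than any power, but they have no
Gaussian bound, and our fields are not Schwartz functions. We do not
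decide whether blow-up occurs for Gaussian data or in a periodic box.

Global classical solutions near a Maxwellian were constructed by Guo
\cite{G} on the torus and by Strain \cite{St} in the whole space. Jang
\cite{J} made the periodic theory uniform in the Knudsen number and
justified the diffusive expansion to every order. Ars\'enio and
Saint-Raymond \cite{AS} study generalized solutions for large data and
their fluid limits. Near vacuum, global solutions are known for neutral
hard spheres \cite{IS} and for the relativistic
Vlasov-Maxwell-Boltzmann system \cite{CL}.

Without collisions, weak solutions are global \cite{DL}. For the
relativistic Vlasov-Maxwell system, singularities require unbounded
momenta \cite{GS}, and global regularity for one species with compactly
supported density is the subject of the recent preprint \cite{OA}. In the
nonrelativistic system particles can travel as fast as light, which is
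the obstruction examined in \cite{GPS}. A recent preprint \cite{VM}
announces finite time blow-up for that collisionless system. We know it
only by its title, we do not use it, and we make no claim of priority in
the collisionless case.

With collisions, singularities from smooth data have been obtained from
imploding Euler flows for the Landau equation \cite{BC} and for the
Boltzmann equation \cite{JS,NC}. These works concern very hard
potentials. The results of \cite{BC,JS} require a kernel exponent above
$\sqrt3$, whereas hard spheres have exponent $1$. To our knowledge,
Theorem \ref{main} is the first blow-up result for \eqref{vmb}.

Our mechanism involves no implosion. A particle faster than light can
follow a path tangent to the backward light cone of a point $(T,0)$.
Such paths form a hypersurface in phase space. If the distribution has
height $\epsilon$ on a layer of thickness $\theta$ along this
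hypersurface, then $|\nabla B(T,0)|$ is of order $\epsilon\theta^{-3/2}$,
while $|\nabla F|$ is only of order $\epsilon\theta^{-1}$. We take
$\epsilon=\theta^{1.49}$. The layer has to be made from smooth data. For
this we send a smooth beam of speed $P\gg1$ through a tube of length
$O(P)$ filled with a vacuum wave of amplitude about $1/P$. This wave is
small in every $H^N$, but it exerts a large force on the beam. One part
of the tube flattens the beam to a thickness below every power of $1/P$.
A second part bends it into contact of arbitrarily high order with the
required hypersurface. Collisions are harmless because the beam crosses
the rest of the plasma in a time $O(1/P)$.

Several ideas are borrowed. Superposing small packets which arrive from
infinity and focus is the principle of dispersive blow-up \cite{BS}.
Amplifying a small perturbation by a hyperbolic flow, and gluing
infinitely many such episodes, is familiar from \cite{BL}. We also use
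Hadamard's graph transform, the lenses and correctors of particle optics,
velocity averaging \cite{GLPS}, and the multiplier of Lions and Perthame
\cite{LP} in the role of a ghost weight \cite{Al}.

Section 3 constructs the vacuum wave and Section 4 follows the beam
through it. Section 5 estimates the field of the beam from above and
below. Section 6 contains a weighted energy estimate which is uniform in
$P$ up to negligible factors. In Section 7 we bound the nonlinear
remainder and prove the results stated above.

\section{The Guiding Field}

Until the end of the proof of Proposition \ref{step}, we fix
$(F^0,U^0)$, $T_0$, $T$ and $N$. Put
\[
r=(T-T_0)/4,\qquad t_i=T_0+ir\quad(i=1,2,3),
\]
so that $T=t_3+r$. Let $\delta>0$ be small depending only on $N$, and fix
an integer $m\ge2/\delta$. The speed $P$ will tend to infinity, and
\[
\lambda=(\log P)^2,\qquad \ell=\lambda^{-1/4},\qquad
\theta=e^{-\lambda r},\qquad\epsilon=\theta^{1.49}.
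\]
The constants $c$, $C$ and those in $O(\cdot)$ may depend on everything
except $P$. We write
\[
a\lesssim b\quad\text{if}\quad a\le\theta^{-C_*\delta}b
\ \text{ for all large }P,
\]
where $C_*$ depends only on the number of derivatives in the estimate,
and not on $\delta$. Thus $P^C\lesssim1$. The symbol $O(\theta^\infty)$
denotes a quantity smaller than every power of $\theta$.

We introduce the coordinates
\[
y=(x_1-r,x_2),\quad w=(v_1,v_2),\quad \zeta=t_3+\frac{x_3}P,\quad
\tau=t-\zeta,\quad s=\frac{v_3}P .
\]
For fast particles we use $\zeta$ as the evolution variable and
$z=(y,w,\tau,s-1)\in\R^6$ as the state. The free particle $z=0$ passes
through $(r,0,0)$ at time $t_3$, on the backward light cone of $(T,0)$.

By a \textit{potential} we mean a function $A=\partial_t\Pi^0$, where
$\Pi^0$ is a finite sum of terms $\chi(\zeta)\pi(t-\zeta,y)$, with
$\chi\in C_c^\infty(T_0,t_3)$ and $\pi$ a smooth solution of the
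two-dimensional wave equation with compactly supported data. Let $\Pi$
solve
\[
\partial_t^2\Pi=\Delta_y\Pi+P^{-2}\partial_\zeta^2\Pi
\]
with the same data as $\Pi^0$ at $t=0$. The Hertz vector $P^{-1}\Pi e_3$
gives an exact solution $V=(E^V,B^V)$ of the vacuum Maxwell equations:
\[
E^V=(P^{-2}\nabla_y\partial_\zeta\Pi,\,-P^{-1}\Delta_y\Pi),\qquad
B^V=P^{-1}(\partial_2\partial_t\Pi,\,-\partial_1\partial_t\Pi,\,0).
\]
Our $\Pi^0$ will have supports in a fixed compact set and derivatives
bounded by powers of $\lambda$ for $0\le t\le T$. By the energy
inequality, each derivative of $\Pi-\Pi^0$ is then $O(P^{-2}\lambda^C)$.
Also,
\begin{equation}\label{Vsize}
|\partial^\alpha V|\le\lambda^{C_\alpha}/P,\qquad
\operatorname{supp}V\subset\{|y|\le C,\ -CP\le x_3\le-cP\}.
\end{equation}
An ion in the field $U^0+V$ obeys
\begin{equation}\label{motion}
\frac{dy}{d\zeta}=\frac ws,\quad \frac{d\tau}{d\zeta}=\frac1s-1,\quad
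\frac{dw}{d\zeta}=\nabla_yA+O(P^{-3/2}),\quad
\frac{ds}{d\zeta}=O(P^{-3/2})
\end{equation}
when $|w|\le\lambda$, $\frac12\le s\le2$ and $\zeta\le t_3-P^{-1/2}$. The
error bounds hold for all derivatives. We call \eqref{motion} without the
errors the \textit{limit system}. We shall take $A=A_{\rm st}+A_p$, where
$A_{\rm st}$ stretches the beam and $A_p$ bends it.

\begin{lem}\label{profile}
There exist $c_0>0$, an even $a\in C_c^\infty(\R)$ and a smooth solution
$\mathsf a(t,Y)$ of the two-dimensional wave equation with the following
properties. The function $\mathsf a$ is even in each of $t,Y_1,Y_2$, has
compactly supported data, and
\begin{gather*}
Y_1a'(Y_1)\ge0,\qquad a'(Y_1)=Y_1\ \text{ for }|Y_1|\le c_0,\\
\mathsf a(t,Y)=\tfrac12\{a(Y_1+t)+a(Y_1-t)\}\ \text{ for }|t|+|Y_2|\le c_0,\\
|\nabla_Y^2\mathsf a|\le\min\{1+\delta,\ C|t|^{-1/2}\}
\quad\text{in operator norm}.
\end{gather*}
\end{lem}

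\begin{proof}
The functions $e^{-Y_1^2/2}$ and $(Y_1e^{-Y_1^2/2})'$ have nonnegative
Fourier transforms and equal $1$ at the origin. So they have norm $1$ in
the Wiener algebra, which contains $H^1(\R)$. By flattening the Gaussian
near $0$ and truncating it far away, we find an even $\gamma\ge0$ in
$C_c^\infty$, equal to $1$ near $0$, such that $\gamma$ and
$(Y_1\gamma)'$ have Wiener norms at most $1+\delta/4$. Let
$a'=Y_1\gamma$ with $a$ compactly supported, and let $\mathsf a$ have the
data $(a(Y_1)\gamma(Y_2/R_0),0)$. The multiplier $\cos(t|D|)$ does not
increase the Wiener norm. Hence
$|\partial_1^2\mathsf a|\le(1+\delta/4)^2$, and the other second
derivatives are $O(1/R_0)$. Take $R_0$ large. The remaining claims follow
from finite speed of propagation and the decay of two-dimensional waves.
\end{proof}

Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$
and to $0$ on $[1,\infty)$. Define
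\[
A_{\rm st}=\lambda^2\ell^2\chi(\zeta)\,\mathsf a(\tau/\ell,y/\ell),\qquad
\chi(\zeta)=\chi_0(\lambda(t_1-\zeta))\,\chi_0(\lambda(\zeta-t_2)).
\]
Let $\Lambda(t)=\lambda$ on $[t_1-\delta r,t_2+\delta r]$ and
$\Lambda(t)=\lambda^{0.95}$ elsewhere. The potential $A_p$ will have
bounded derivatives. Since $\lambda^2\ell^{1/2}\ll\lambda^{1.9}$, Lemma
\ref{profile} gives
\begin{equation}\label{Vlip}
|\nabla_x\cL[V]|\le(1+2\delta)\Lambda(t)^2|v|/P+1 .
\end{equation}
The finest scale present at time $t$ will be
\[
\sigma(t)=\exp\Big\{-\int_0^t\Lambda\Big\}.
\]
Up to factors $\lesssim1$, it equals $1$ before $t_1$,
$e^{-\lambda(t-t_1)}$ on $[t_1,t_2]$, and $\theta$ after $t_2$.

We turn to $A_p$. For a potential supported in $t_2<\zeta<t_3$, solve the
limit system with the value $z$ at $\zeta=t_2$, and set
\[
\varphi_\infty(z)=|(r,0)+y(t_3)|+\tau(t_3)-r .
\]
This is the value of $|x|+t-T$ when the particle crosses $x_3=0$. Let
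$\Sigma_\infty=\{y_1=0\}\subset\R^6$, and let
$\Gamma\subset\Sigma_\infty$ be the $w_1$-axis.

\begin{lem}\label{lens}
There exist a finite dimensional linear family $A_p$ of such potentials,
and a parameter $p_*$ for which $z=0$ solves the limit system, such that:

(i) The $m$-jet of $\varphi_\infty(\cdot;p)|_{\Sigma_\infty}$ at $0$
vanishes for $p=p_*$, and the map from $p$ to this jet is a submersion at
$p_*$.

(ii) If $z\in\Gamma\setminus\{0\}$ and $\varphi_\infty(z;p_*)=0$, then
$\partial_p\varphi_\infty(z;p_*)$ is not a multiple of
$\partial_p\varphi_\infty(0;p_*)$.
\end{lem}

\begin{proof}
A polynomial solution of the wave equation in $(\tau,y)$ is the
$\tau$-derivative of another one. By truncating Cauchy data, we see that
its product with any cutoff in $\zeta$ agrees with a potential near
$(\tau,y)=0$. We describe potentials by these polynomials. Choose open
intervals $J_1<J_2$ with disjoint closures in $(t_2+r/2,t_3)$.

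\medskip
\textbf{Step One} : \textit{The linear terms.}

Take $\frac12(y_2^2-y_1^2)$ times a cutoff which equals $1$ on $J_1$ and
vanishes outside a small neighborhood of $J_1$. Add
$\mu\chi_2(\zeta)(y_2^2-y_1^2)$, with a nonzero $\chi_2\ge0$ in
$C_c^\infty(J_2)$. The linear part of $\varphi_\infty$ is
$y_1(t_3)+\tau(t_3)$. As $\mu\to\infty$, the solution with $y_1(t_2)=0$
and $w_1(t_2)=1$ of the linearized system acquires more and more zeros.
So $y_1(t_3)=0$ for some $\mu$, which we fix. This removes the
coefficient of $w_1$.

Let $n(\zeta)=\partial y_1(t_3)/\partial w_1(\zeta)$. It is a nonzero
solution of the same second order equation, so its zeros are isolated. A
potential $\chi_3(\zeta)y_1\tau$ with $\chi_3\in C_c^\infty(J_2)$ adds
$\int\chi_3n\,\tau(\zeta)\,d\zeta$ to the linear part and does not change
$n$. Since $\tau(\zeta)=\tau-(s-1)(\zeta-t_2)$ to first order, a choice
of $\chi_3$ removes the coefficients of $\tau$ and $s-1$. Those of $y_2$
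and $w_2$ are already zero.

\medskip
\textbf{Step Two} : \textit{All homogeneous terms can be controlled.}

Let $k\ge0$, $\omega\in S^1$ and $\chi_4\in C_c^\infty(J_1)$. The first
variation of $\varphi_\infty$ in the direction
$\chi_4(\zeta)(\tau+\omega\cdot y)^{k+1}$ has no terms of degree less
than $k$. Its term of degree $k$ is
\begin{equation}\label{xray}
(k+1)\,\omega_1\int\chi_4\,n\,\{\tau(\zeta)+\omega\cdot y(\zeta)\}^k\,d\zeta,
\end{equation}
computed along the linearized flow. In suitable linear coordinates
$(b_0,\dots,b_4)$ on $\Sigma_\infty$, this flow is given on $J_1$ by
\[
\tau=b_0+b_1\zeta,\qquad y_1=b_2\sin(\zeta+\zeta_0),\qquad
y_2=b_3e^\zeta+b_4e^{-\zeta}.
\]
We claim that the expressions \eqref{xray} span all forms of degree $k$
in $b$. If not, then by duality a nonzero polynomial in four variables
vanishes at
\[
(\zeta,\ \omega_1\sin(\zeta+\zeta_0),\ \omega_2e^\zeta,\ \omega_2e^{-\zeta})
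\]
for all $\zeta\in J_1$ and $\omega\in S^1$. The functions
$\zeta^{i_1}\sin^{i_2}(\zeta+\zeta_0)e^{l\zeta}$ with $i_1,i_2\ge0$ and
$l\in\mathbb Z$ are linearly independent. Hence the coefficients of the
polynomial satisfy
\[
\omega_1^{i_2}\sum_{i_3-i_4=l}c_{i_1i_2i_3i_4}\,\omega_2^{i_3+i_4}=0
\quad\text{on }S^1
\]
for each $(i_1,i_2,l)$. So they all vanish, and the claim follows.

For $k\ge2$, adding such potentials with any coefficients leaves the
terms of degree less than $k$ unchanged, and changes the term of degree
$k$ exactly by \eqref{xray}. We can therefore remove the terms of degree
$2,\dots,m$ one after another. Include in the family enough of these
potentials for each $k=0,\dots,m$. The differential of the jet is then
block triangular with surjective diagonal blocks. This proves (i).

\medskip
\textbf{Step Three} : \textit{The other zeros on $\Gamma$.}

By (i), there is a direction in $p$ along which the variation of
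$\varphi_\infty|_\Gamma$ is $w_1+O(w_1^2)$. This gives (ii) near $0$. The
remaining zeros form a compact set, because the force is bounded. Let $z$
be one of them. For $t_2<\zeta<t_2+r/2$ its trajectory is free and lies
off the axis $y=0$. At fixed $(\tau,s)$ the flow is a diffeomorphism in
$(y,w)$, so the gradient of $\varphi_\infty$ with respect to
$(y,w)(\zeta)$ is nonzero. Since the motion is free, the gradient with
respect to $w(\zeta)$ cannot vanish for all these $\zeta$. Hence some
potential supported in this range of $\zeta$, and vanishing near
$(\tau,y)=0$, has a nonzero first variation at $z$. It has no effect near
$z=0$. By compactness finitely many such potentials suffice. We add them
to the family, with coefficient zero in $p_*$.
\end{proof}

From now on $p$ lies in a small fixed ball around $p_*$. All upper bounds
will be uniform in $p$.

\section{The Beam}

Let $\psi\in C_c^\infty(\R^6)$ be supported in the unit ball, with
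$0\le\psi\le1$ and $\psi=1$ on the ball of radius $1/2$. Put
$x^0=(r,0,-Pt_3)$ and
\[
\mathcal D=\partial_t+v\cdot\nabla_x+\cL[U^0+V]\cdot\nabla_v .
\]
Define $h=(h_+,h_-)\ge0$ by
\begin{equation}\label{hdef}
\begin{gathered}
\mathcal Dh+\nu[F^0]h=0,\\
h_+(0)=\epsilon\,\psi\Big(\frac{x-x^0}{\theta^\delta},\frac{v-Pe_3}{\theta^\delta}\Big),
\qquad
h_-(0)=\epsilon\,\psi\Big(\frac{x-x^0}{\theta^\delta},\frac{v}{\theta^\delta}\Big).
\end{gathered}
\end{equation}
The electrons $h_-$ only serve to make $\rho[h](0)=0$. They stay near
$x^0$ and never meet $V$. By the \textit{beam} we mean the ion
trajectories which start in the support of $h_+(0)$. Volumes are taken in
phase space. On a section $\zeta=\text{const}$, the invariant volume is
$P^2s\,dz$.

Let $\zeta_2=t_2+2/\lambda$, and let $z_*$ be the state at $\zeta_2$ of
the central trajectory, which starts at $(x^0,Pe_3)$. Up to this section
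the beam does not depend on $p$.

\begin{lem}\label{beam}
We have $z_*=O(P^{-1/2})$. In the ball $|z-z_*|\le1/\lambda$ of the
section $\zeta_2$ there is a hypersurface $\Sigma\ni z_*$, which is a
graph over $\Sigma_\infty$ with $C^{m+1}$ norm $O(1/\lambda)$, such that
the following hold.

(i) The beam consists of an early part, which never enters
$|x|\le2\lambda^{2/3}$, and a late part of volume $\lesssim\theta$. At
$\zeta_2$ the late part satisfies
\[
|y_1|\le C(1+|w_1|)/\lambda,\qquad |(y_2,w_2,\tau,s-1)|\le P^{-1/2}.
\]
On the whole beam $|v-Pe_3|\le2P^{1/2}$ for $t\le T$.

(ii) If $z$ is in the beam and $|z-z_*|\le\theta^\delta$, then $z$ is
late and $\operatorname{dist}(z,\Sigma)\lesssim\theta$.

(iii) If $|z-z_*|\le\theta^{4\delta}$ and
$\operatorname{dist}(z,\Sigma)\le\theta^{1+4\delta}$, then $z$ comes from
a point where $h_+(0)=\epsilon$.

(iv) Let $t_1\le t'\le t_2$. Apart from a set of volume
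$\lesssim\sigma(t')$, the beam does not meet the support of $A_{\rm st}$
after the time $t'+3\delta r$.
\end{lem}

\begin{proof}
Use the variable $\xi=\lambda(\zeta-t_1)$ and the unknowns
\[
Y=y_1/\ell,\qquad Z=w_1/(\lambda\ell),\qquad X_0=(y_2,w_2,\tau,s-1)/\ell .
\]
For $|X_0|\le c_0/4$, and up to errors $O(P^{-1})$ in every $C^k$, the
system \eqref{motion} becomes
\begin{equation}\label{scaled}
Y'=\frac Zs,\quad
Z'=\frac\chi2\Big\{a'\Big(Y+\frac\tau\ell\Big)+a'\Big(Y-\frac\tau\ell\Big)\Big\},\quad
X_0'=\frac{(w_2,0,1-s,0)}{\lambda\ell s}.
\end{equation}
Hence $|X_0|\le C\lambda/P$ on the beam up to $\zeta_2$. By symmetry, the
axis $y=w=0$ is invariant for the field $V$ in this region. There
$U^0=O(e^{-cP^2})$, which is negligible even after amplification by
$e^{C\lambda}$. So the central trajectory stays within $O(P^{-1})$ of the
origin in the new variables.

On $0\le\xi\le\lambda r$ we have $\chi=1$. Put $X_\pm=Z\pm\sqrt s\,Y$ and
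$X=(X_+,X_-,X_0)$, and subtract the values on the central trajectory. For
$|X|\le2c_1$, where $c_1\ll c_0$ is fixed,
\begin{equation}\label{hyp}
X_\pm'=\pm X_\pm/\sqrt s+O(P^{-1}|X|),\qquad
X_0'=O(\lambda^{-1}|X_0|)+O(P^{-1}|X|).
\end{equation}

\medskip
\textbf{Step One} : \textit{The surface.}

We look for a polynomial $G(\xi;X_+,X_0)$ of degree $m$, without constant
term and zero at $\xi=0$, whose graph $X_-=G$ is invariant up to order
$m$. While its coefficients are bounded by $1$, they solve an ordinary
differential equation of the form
\[
G'=-(1+X_+\partial_{X_+})G+o(1)|G|+O(P^{-1}).
\]
The operator $1+X_+\partial_{X_+}$ is diagonal on monomials, with
eigenvalues at least $1$. So the coefficients remain $O(P^{-1})$. The
function $S=X_--G$ then satisfies
\begin{equation}\label{S}
S'=-(1+o(1))S+O(|X|^{m+1}).
\end{equation}
Let $\Sigma$ be the image of $\{S=0\}$ under the flow from $t_2$ to
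$\zeta_2$. Near the origin, the flow of \eqref{scaled} over this interval
is linear in $(Y,Z)$. It sends the line $Z=\sqrt s\,Y$ to a line
$Y=k(s)Z$, with $k$ smooth and positive. So $\Sigma$ is given by
$y_1=\lambda^{-1}k(s)w_1+O(P^{-1/2})$ in $C^{m+1}$.

\medskip
\textbf{Step Two} : \textit{Escape.}

At $\xi=0$ the beam lies in $|X|\le\theta^{3\delta/4}$. By \eqref{hyp},
the cone $|X_+|\ge|X_-|+|X_0|$ is forward invariant, and inside it
$|X_+|$ grows at a rate at least $1/2$. Before a trajectory enters the
cone, $|X|\le C\theta^{3\delta/4}$. Therefore, once
$|X|\ge\theta^{\delta/2}$, the value $|X_+|=c_1$ is reached within a
further $\xi$-time $\delta\lambda r+C$, unless $\zeta=t_2$ comes first.

Call a trajectory early if it reaches $|X_+|=c_1$ by $\zeta=t_2$, and
late otherwise. Up to that moment $X_-=O(P^{-1})$. So at that moment $Y$
and $Z$ have the same sign and size about $c_1/2$. Since $Ya'(Y)\ge0$,
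\eqref{scaled} shows that an early trajectory keeps $c\le|Z|\le C$,
leaves the support of $A_{\rm st}$ within a $\xi$-time $O(1)$, and does
not return. At $\zeta_2$ it has $y_1w_1>0$ and
$c\lambda^{3/4}\le|w_1|\le C\lambda^{3/4}$. The force of $A_p$ is
bounded, so this trajectory misses the origin by at least
$c\lambda^{3/4}$.

If $|X|\le\theta^{\delta/2}$ up to some $\xi$, then \eqref{S} and
$m\ge2/\delta$ give $|S(\xi)|\lesssim e^{-\xi}$. These trajectories have
volume $\lesssim e^{-\xi}$, and (iv) follows. Late trajectories are of
this kind for $\xi=(1-2\delta)\lambda r$, so they have volume
$\lesssim\theta$. They have $X_-=O(P^{-1})$ at $t_2$, which gives the
bound on $y_1$. The field $U^0$ changes the velocity of a beam particle
by $O(1)$, since the particle spends a time $O(1/P)$ in each unit
interval of $x_3$. This proves (i). A trajectory as in (ii) can never
have had $|X|\ge\theta^{\delta/2}$. So $|S(\lambda r)|\lesssim\theta$,
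and (ii) follows.

\medskip
\textbf{Step Three} : \textit{Backward trajectories.}

A point as in (iii) has $|X|\le\theta^{3\delta}$ and
$|S|\le\theta^{1+3\delta}$ at $\zeta=t_2$. Follow it backward. As long as
$|X|\le\theta^{2\delta}$, \eqref{S} gives $|S|\le2\theta^{5\delta/2}$. By
\eqref{hyp}, the backward growth of $|X_+|+|X_0|$ is at most
$o(1)(|X_+|+|X_0|+|S|)$. Hence $|X|\le C\theta^{9\delta/4}$ down to
$\xi=0$. The map from there to the time $t=0$ is Lipschitz with constant
$P^C$, and (iii) follows.
\end{proof}

\begin{lem}\label{hest}
For $0\le t\le T$ and $\sigma=\sigma(t)$,
\[
\|(\sigma\nabla_{x,v})^kh(t)\|_{L^\infty}\lesssim\epsilon\quad(k\ge0),\qquad
\|(\sigma\nabla_{x,v})^kh(t)\|_{L^2}\lesssim\epsilon\sigma^{1/4}\quad(k\ge1).
\]
\end{lem}

\begin{proof}
Along the beam, $\int\la v\ra e^{-c|x|^2}dt\le C$. This controls the
contributions of $U^0$ and $\nu[F^0]$. Measure a variation $(\dot x,\dot
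v)$ by $\Lambda|\dot x|+|\dot v|$. By \eqref{Vlip}, the differential of
the flow from $t$ back to $t'\le t$ is $\lesssim\sigma(t')/\sigma(t)$.
The higher variations solve the same linear equation, with products of
lower ones as sources. By induction, the $k$-th differential is
$\lesssim(\sigma(t')/\sigma(t))^k$. This gives the first bound.

The second bound follows from the first if $t\le t_1$. Otherwise let $t'$
be the midpoint of $t_1$ and $\min(t,t_2)$, and use Lemma \ref{beam}(iv).
The exceptional set has volume $\lesssim\sigma^{1/2}$. On the rest of the
beam the stretching stops at $t'+3\delta r$, so there
$|\nabla^kh|\lesssim\epsilon\sigma^{-k/2}$. The derivatives of $h_-$ are
$\lesssim\epsilon$.
\end{proof}

\section{The Radiated Field}

Let $U^h=(E^h,B^h)$ solve the two evolution equations of Maxwell with the
current $j[h]$ and zero data. We first bound it from above by means of a
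version of the averaging lemma of \cite{GLPS}.

\begin{lem}\label{avg}
If $f$ is supported in $|v|\le2P^2$ and $t\le T$, then
\[
\|(\rho,j)[f]\|_{L^2(0,t;H^{1/2-\delta})}\le
P^C\big\{\|f\|_{L^\infty(0,t;L^2)}+\|\mathcal Df\|_{L^1(0,t;L^2)}\big\}.
\]
\end{lem}

\begin{proof}
By Duhamel's formula, it suffices to treat $\mathcal Df=0$ on an interval
of length $P^{-5}$. Low frequencies are handled by the Cauchy-Schwarz
inequality. Let $G(t,x)$ have spatial frequencies of size $\mu\ge1$. By
duality and conservation of volume, we need to estimate the integral in
$(t,t')$ of
\[
I(t,t')=\iint G(t,x)\,G(t',X(t';t,x,v))\,\phi\,dxdv .
\]
Here $X$ is the position along the characteristic, and $\phi$ is
supported in $|v|\le3P^2$ with $C^1$ norm at most $P^C$. On our interval,
$\partial_vX=(t'-t)(\mathrm{Id}+o(1))$ and $\partial_v^2X=O(|t'-t|)$.
Write the second factor as $\mu^{-1}(\nabla\cdot\tilde G)(t',X)$, with
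$\|\tilde G\|_{L^2}\le C\|G\|_{L^2}$, and integrate by parts in $v$. The
Cauchy-Schwarz inequality and conservation of volume give
\[
|I(t,t')|\le P^C(1+\mu|t-t'|)^{-1}\|G(t)\|_{L^2}\|G(t')\|_{L^2}.
\]
By Schur's test, the integral is at most
$P^C\mu^{-1}\log(2+\mu)\|G\|_{L^2_{t,x}}^2$. Now sum over dyadic $\mu$.
\end{proof}

Apply this lemma to the $x$-derivatives of $h$, use Lemma \ref{hest}, and
interpolate. For $0\le\beta\le4$ we obtain
\begin{equation}\label{Uh}
\|(\rho,j)[h]\|_{L^2(0,t;H^{\beta+1/2-\delta})}
+\|U^h(t)\|_{H^{\beta+1/2-\delta}}
\lesssim\epsilon\,\sigma(t)^{-\beta+\min(\beta,1)/4}.
\end{equation}

Near the origin there is a better bound. Let $\mathfrak n(t,x)$ be the
integral in $v$ of the indicator of the beam, multiplied by a smooth
cutoff which equals $1$ for $|x|\le\lambda^{2/3}$ and $0$ for
$|x|\ge2\lambda^{2/3}$. Only the late part contributes. So
$\|\mathfrak n(t)\|_{L^1}\lesssim\theta$, and Lemma \ref{avg} gives
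$\|\mathfrak n\|_{L^2H^{1/2-\delta}}\lesssim\theta^{1/2}$. We split at
the frequency $\theta^{-1/4}$ and use Bernstein's inequality below it.
Together with Lemma \ref{hest} and finite speed of propagation, this
gives
\begin{equation}\label{local}
\|\mathfrak n\|_{L^2_{t,x}}\lesssim\theta^{5/8},\qquad
\|(\sigma\nabla)^kU^h(t)\|_{L^2(|x|\le\lambda^{0.6})}\lesssim\epsilon\theta^{5/8}.
\end{equation}
Here we used that both functions vanish in these regions for $t\le t_2$.

We now show that the radiation focuses. Fix a nonzero $M\ge0$ in
$C_c^\infty(1,2)$, and put $K=\theta^{-0.998}$.

\begin{lem}\label{focus}
For large $P$ there is a parameter $p$, tending to $p_*$, such that
\[
\mathcal I(p):=\big[M(|D|/K)\,\partial_1B^h_2\big](T,0)\ge\theta^{-0.004}.
\]
\end{lem}

\begin{proof}
\textbf{Step One} : \textit{The field of one trajectory.}

We have $(\partial_t^2-\Delta)B^h=\nabla\times j[h]$ with zero data. The
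kernel of the operator $M(|D|/K)\sin(t|D|)/|D|$ is
\[
\mathcal G(t,x)=\frac1{4\pi^2|x|}\int M(\mu/K)
\{\cos\mu(|x|-t)-\cos\mu(|x|+t)\}\,d\mu .
\]
Let $d\mathfrak m=P^2s\,h_+dz$ be the mass of the beam on the section
$\zeta_2$. It does not depend on $p$. Up to $O(\theta^\infty)$,
\[
\mathcal I(p)=\int\Psi(z,p)\,d\mathfrak m(z),\qquad
\Psi=\int e^{-\int\nu[F^0]dt}\Big(\frac{v_1}{v_3}\partial_1\partial_3
-\partial_1^2\Big)\mathcal G(T-t,x)\,dx_3,
\]
where the integrals in $\Psi$ follow the trajectory of $z$. Since
$\mathcal G$ is negligible for $|x|\ge T+1$, we may insert a cutoff to
$|x_3|\le T+2$. We may also discard the early part, and the late part with
$|w_1|\ge C_0$ for a large $C_0$. By Lemma \ref{beam}(i), what remains
lies within $o(1)$ of a compact segment of $\Gamma$.

Near the origin use $x_3$ as the evolution variable. The field $U^0$
changes $w$ by $O(1)$, but for bounded $x_3$ it has changed $(y,t)$ only
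by $O(1/P)$. The same holds for all derivatives in $(z,p)$. So on
$|x_3|\le T+2$, the functions $y$ and $t$ of $(x_3,z,p)$ converge in
every $C^k$ to the values $y(t_3)$ and $t_3+\tau(t_3)$ of the limit
system. In particular $T-t$ is close to $r$, and the second cosine in
$\mathcal G$ is negligible.

Consider the phase $\Phi=|x|+t-T$. If $|\varphi_\infty(z;p_*)|\ge r/2$,
then $|\Phi|+|\partial_{x_3}\Phi|\ge c$, and integration by parts in
$\mu$ or $x_3$ gives $\Psi=O(\theta^\infty)$. Otherwise $\Phi$ has a
single critical point in $x_3$, a nondegenerate minimum near $x_3=0$. Its
value $\varphi(z;p)$ converges to $\varphi_\infty(z;p)$ in every $C^k$.
Stationary phase gives
\begin{equation}\label{Psi}
\Psi=\operatorname{Re}\int M(\mu/K)\,\mu^{3/2}\,b(z,p,\mu)\,
e^{i\mu\varphi(z;p)}d\mu+O(\theta^\infty).
\end{equation}
Here $b$ is a symbol of order zero in $\mu$, with bounded derivatives in
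$(z,p)$, and $b=e^{i\pi/4}b_0(z,p)+O(1/\mu)$. The function $b_0$ is real.
Near $z_*$ we have $b_0\ge c$, because there $x_1/|x|$ is close to $1$ at
the critical point, and $\int\nu[F^0]dt\le C$.

\medskip
\textbf{Step Two} : \textit{Tuning.}

Parametrize $\Sigma$ by its projection on $\Sigma_\infty$. The map from
$p$ to the $m$-jet of $\varphi(\cdot;p)|_\Sigma$ at $z_*$ converges in
$C^2$ to the map in Lemma \ref{lens}(i). By the implicit function
theorem, it vanishes at some $\bar p$ which tends to $p_*$. Lemma
\ref{beam}(ii) then gives
\begin{equation}\label{flat}
|\varphi(z;\bar p)|\lesssim\theta\quad\text{for $z$ in the beam with }
|z-z_*|\le\theta^\delta .
\end{equation}
Let $\mathcal H$ be the kernel of $\partial_p\varphi(z_*;\bar p)$, and
let $q(z)$ be the restriction of $\partial_p\varphi(z;\bar p)$ to
$\mathcal H$. Then $q(z_*)=0$. By the submersion property, $dq(z_*)$ is
injective on the tangent space of $\Sigma$, uniformly in $P$. The
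differential $d_z\varphi(z_*;\bar p)$ vanishes on this tangent space. It
is bounded away from zero, because the limit flow is a diffeomorphism.
Combining these facts near $z_*$ with Lemma \ref{lens}(ii) elsewhere, we
get
\begin{equation}\label{sep}
|\varphi(z;\bar p)|+|q(z)|\ge c|z-z_*|
\end{equation}
at all points of the beam for which we use \eqref{Psi}.

\medskip
\textbf{Step Three} : \textit{Averaging over the parameter.}

The distant parts of the beam could interfere with the part that we have
tuned. We remove them by an average. Let $\varpi$ be a smooth compactly
supported probability density on $\mathcal H$ with $\hat\varpi\ge0$. Put
\[
p(\varsigma)=\bar p+K^{-1}\theta^{-2\delta}\varsigma,\qquad
\bar\Psi(z)=\int\Psi(z,p(\varsigma))\,\varpi(\varsigma)\,d\varsigma .
\]
With all derivatives in $\varsigma$,
\[
K\varphi(z;p(\varsigma))=K\varphi(z;\bar p)+\theta^{-2\delta}q(z)\cdot\varsigma
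+O(K^{-1}\theta^{-4\delta}).
\]
If $|z-z_*|\ge\theta^\delta$, then \eqref{sep} allows us to integrate by
parts in $\mu$ or in $\varsigma$, and $\bar\Psi(z)=O(\theta^\infty)$. If
$z$ is in the beam and $|z-z_*|\le\theta^\delta$, then \eqref{flat} gives
\[
K^{-5/2}\bar\Psi(z)=\frac{b_0(z,\bar p)}{\sqrt2}\int M(\mu)\mu^{3/2}
\hat\varpi(\mu\theta^{-2\delta}q(z))\,d\mu+O(\theta^{0.001}).
\]
This part of the beam has mass $\lesssim\epsilon\theta$. The first term
on the right is nonnegative. It is at least $c$ on the set of Lemma
\ref{beam}(iii), which has mass $\gtrsim\epsilon\theta$. Hence the
average of $\mathcal I(p(\varsigma))$ is
$\gtrsim K^{5/2}\epsilon\theta=\theta^{-0.005}$, and some $\varsigma$
does at least as well.
\end{proof}

We fix this value of $p$.

\section{Uniform Weighted Energy Estimate}

Let $(F,U)$ be the localized solution with data $(F^0+h,U^0+V)(0)$. These
data satisfy the divergence constraints. Write
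\[
F=F^0+h+g,\qquad U=U^0+V+u,\qquad u=U^h+e .
\]
Then $e$ solves the evolution equations of Maxwell with the current
$j[g]$, and $g$ and $e$ vanish initially. With
$\mathcal D_u=\mathcal D+\cL[u]\cdot\nabla_v$,
\begin{equation}\label{geq}
\mathcal D_ug=\cQ(F^0,g)+\cQ(g,F^0)-\cL[e]\cdot\nabla_vF^0+R,
\end{equation}
where
\begin{equation}\label{R}
\begin{split}
R={}&-\cL[u]\cdot\nabla_vh-\cL[V+U^h]\cdot\nabla_vF^0\\
&+\cQ(F^0,h)+\cQ^+(h,F^0)+\cQ(h+g,h+g).
\end{split}
\end{equation}

We work either with $k=3$ derivatives up to the time $\bar t=T$, or with
an arbitrary $k\ge3$ up to $\bar t=T_0$. Set
\[
\kappa(t)=\frac k3\int_t^{\bar t}\Lambda,\qquad
H=\frac{x\cdot v}{\la x\ra\la v\ra},
\]
\[
W_2=\la v\ra^{10}\exp\Big\{-H+\frac{\la x\ra}P+\frac{2e^{-t}|v|^2}{P^2}
+\kappa\Big(\frac{|v|^2}{P^2}-1\Big)_+\Big\},\qquad
W_\infty=\la v\ra^{10}W_2 .
\]
The term $H$ records that fast particles cross the background quickly.
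The term with $\kappa$ pays for the additional stretching of particles
faster than the beam. We also put
\[
[f](t,x)=\sup_v\ \la v\ra^{20}e^{(2e^{-t}+\kappa)|v|^2/P^2}|f|,
\quad\text{so that}\quad [f]\le Ce^{\kappa}\|W_\infty f\|_{L^\infty_v}.
\]

\begin{lem}\label{coll}
Let $\cQ$ denote $\cQ(f,g)$ or $\cQ(g,f)$. At each $(t,x)$, with an
absolute constant $C$,
\begin{align*}
\|\la v\ra^{a-1}W_2\cQ\|_{L^2_v}&\le C[f]\,\|\la v\ra^aW_2g\|_{L^2_v}
\qquad(a=0,\tfrac12),\\
\|\la v\ra^{-1}W_\infty\cQ\|_{L^\infty_v}&\le C[f]\,\|W_\infty g\|_{L^\infty_v}.
\end{align*}
The same bounds hold for the gain and loss terms separately.
\end{lem}

\begin{proof}
The loss terms are estimated directly. The gain term is a constant
multiple of $\int|v-v_*|f(v_*')g(v')\,dv_*d\omega$, where now
$v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\omega$. It is symmetric in $f$
and $g$. Since $|v|^2\le|v'|^2+|v_*'|^2$ and $|H|\le1$, the exponential
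factor of the weight at $v$ is at most a constant times its value at $v'$
times $e^{(2e^{-t}+\kappa)|v_*'|^2/P^2}$. Also, both $\la v\ra$ and
$|v-v_*|$ are at most $\la v'\ra\la v_*'\ra$. The first bound now follows
from Young's inequality \cite{ACG},
\begin{equation}\label{young}
\Big\|\int f(v_*')g(v')\,dv_*d\omega\Big\|_{L^2_v}\le C\|f\|_{L^1_v}\|g\|_{L^2_v}.
\end{equation}
The second follows from the classical estimate
$Q^+(\la\cdot\ra^{-20},\la\cdot\ra^{-20})\le C\la v\ra^{-19}$, a
consequence of Carleman's representation (cf.\ \cite{Ar}).
\end{proof}

Let $\ts=\theta^\delta\sigma^{1+2\delta}$ and
$\partial=(\nabla_x,\Lambda\nabla_v)$. Up to factors $\lesssim1$, the
operator $\ts\partial$ is the same as $\sigma\nabla_{x,v}$. For
$q\in\{2,\infty\}$ and $l\le k$ define
\begin{gather*}
\|g\|_{l,q}=\sum_{i\le l}\|W_q\ts^i\partial^ig\|_{L^q_{x,v}},\qquad
\|e\|_{l,q}=\sum_{i\le l}\ts^i\|\nabla^ie\|_{L^q_x},\\
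\cS_{l,q}=\sum_{i\le l}\big\|\la v\ra^{-1}W_q\ts^i
\big\{\partial^iR-[\partial^i,\cL[u]\cdot\nabla_v]g\big\}\big\|_{L^q_{x,v}}.
\end{gather*}

\begin{lem}\label{energy}
Let $\eta_0$ be a sufficiently small absolute constant. Suppose that
$\|u\|_{L^\infty}\le1$ on $[0,t]\subset[0,\bar t]$. Then on this
interval, for $l\le k$,
\begin{align}
\sup\{\|g\|_{k,2}+\|e\|_{k,2}\}&\lesssim\|\cS_{k,2}\|_{L^2_t},\label{en2}\\
\sup\|g\|_{l,\infty}&\lesssim\big\|\cS_{l,\infty}+\|e\|_{l,\infty}\big\|_{L^2_t}.\label{eninf}
\end{align}
\end{lem}

\begin{proof}
We have $v\cdot\nabla_xH\ge(\la v\ra-1)\la x\ra^{-3}$ and
$|\nabla_vH|\le C/\la v\ra$. The other factors of the weights are radial
in $v$, so the magnetic force does not act on them. Hence
\[
\mathcal D_u\log W_q\le C-d,\qquad
d=\frac{\la v\ra}{\la x\ra^3}+\frac{e^{-t}\la v\ra^2}{P^2}
+\frac k3\Lambda\Big(\frac{|v|^2}{P^2}-1\Big)_+ .
\]
The commutator of $\mathcal D$ with $\partial$ is a $6\times6$ matrix
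acting on $\partial g$. By \eqref{Vlip}, its quadratic form is bounded by
\[
\frac12\Big\{\Lambda+\frac{|\nabla_x\cL[U^0+V]|}\Lambda\Big\}+C
\le(1+2\delta)\Lambda\Big\{1+\frac14\Big(\frac{|v|^2}{P^2}-1\Big)_+\Big\}+C+o(1)d .
\]
On the tensor $\partial^ig$ this rate is multiplied by $i\le k$. The part
$i(1+2\delta)\Lambda$ is cancelled by the time derivative of $\ts^i$. The
remaining part is at most $C+\frac45d$.

Put $G_i=W_q\ts^i\partial^ig$ and $|G|^2=\sum_i|G_i|^2$. Commutators with
two or more derivatives of $\cL[U^0+V]$, and collision terms with a
derivative on $F^0$, carry an extra factor $\ts$. Their coefficients are
at most $\ts\lambda^C\la v\ra=o(1)d$. We obtain
\begin{equation}\label{point}
\tfrac12\mathcal D_u|G|^2+\tfrac16d|G|^2\le C|G|^2+|G|\,(\mathrm I+\mathrm{II}+\mathrm{III}).
\end{equation}
Here $\mathrm I$ comes from the two collision terms in \eqref{geq},
$\mathrm{II}$ comes from $\cL[e]\cdot\nabla_vF^0$, and $\mathrm{III}$
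consists of the terms measured by $\cS$.

Since $F^0$ is dilute and localized, $[F^0]\le2\eta_0\la x\ra^{-3}$ for
large $P$. Lemma \ref{coll} gives
\[
\iint|G|\,\mathrm I\le(C\eta_0+o(1))\iint d|G|^2\quad(q=2),\qquad
\mathrm I\le(C\eta_0+o(1))\,d\,\|G\|_{L^\infty}\quad(q=\infty).
\]
The constant in front of $\eta_0$ does not depend on $k$, since the
undifferentiated $F^0$ acts on each component of $G$ in the same way. We
fix $\eta_0$ so that $C\eta_0\le1/100$. Next,
$\|\mathrm{II}\|_{L^q}\le C\|e\|_{l,q}$, and
\[
|G|\,\mathrm{III}\le\tfrac1{100}d|G|^2+CP^2(\la v\ra^{-1}\mathrm{III})^2 .
\]
For $q=2$, integrate \eqref{point} and add the energy inequality for $e$,
in which the current is bounded by $C\|g\|_{k,2}$. Gronwall's lemma gives
\eqref{en2}. For $q=\infty$, integrate \eqref{point} along
characteristics with the integrating factor given by $d$. The term
$\mathrm I$ contributes a small fraction of the supremum and is absorbed.
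This gives \eqref{eninf}. The two jumps of $\Lambda$ cost only powers of
$\lambda$.
\end{proof}

\section{The Remainder and the Singularity}

\begin{proof}[Proof of Proposition \ref{step}]
\textbf{Step One} : \textit{Existence up to the time $T$.}

Take $k=3$ and $\bar t=T$, so that $e^\kappa\lesssim\theta^{-1}$. We use
a continuity argument. Assume that on $[0,t]$
\begin{equation}\label{boot}
\cE_2:=\sup\{\|g\|_{3,2}+\|e\|_{3,2}\}\le\theta^{2.04},\qquad
\cE_\infty:=\sup\|g\|_{1,\infty}\le\theta^{1.02}.
\end{equation}
By \eqref{Uh},
\begin{equation}\label{uH2}
\|u\|_{H^2}\lesssim\epsilon\theta^{-5/4}+\theta^{-2}\cE_2\lesssim\theta^{0.04},
\end{equation}
so Lemma \ref{energy} applies.

The field $u$ solves the full Maxwell system with the sources
$(\rho,j)[h+g]$ and zero data. For its divergence-free part we use the
Strichartz inequality \cite{GV},
\[
\|e^{it|D|}f\|_{L^a_tL^q_x}\le C\|f\|_{H^{1-2/q}},\qquad
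\tfrac1a+\tfrac1q=\tfrac12,\quad 2\le q<\infty .
\]
For its gradient part we use Gauss's law at high frequencies and the
energy inequality at low frequencies. By Sobolev embedding,
\begin{align*}
\|\nabla^iu\|_{L^2_tL^\infty}&\le C\|(\rho,j)[h+g]\|_{L^2_tH^{i+1+\delta}}\quad(i=0,1),\\
\|\nabla^2u\|_{L^2_tL^{1/\delta}}&\le C\|(\rho,j)[h+g]\|_{L^2_tH^3}.
\end{align*}
Apply these estimates up to each of the $O(\lambda)$ times at which
$\sigma$ is halved, and use \eqref{Uh}. The function
\[
b(t)=\|u\|_{L^\infty}+\sigma\|\nabla u\|_{L^\infty}+\sigma^2\|\nabla^2u\|_{L^{1/\delta}}
\]
then satisfies
\begin{equation}\label{b}
\|b\|_{L^2_t}\lesssim\epsilon\theta^{-3/8}+\theta^{-1}\cE_2\lesssim\theta^{1.04}.
\end{equation}

We now estimate the contributions to $\|\cS_{3,2}\|_{L^2_t}$. The
functions $h$ and $\cQ(h,h)$ are supported in $|x|\le CP$,
$|v|\le P+CP^{1/2}$, where the weights are $\lesssim1$.

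(a) Consider $\cL[U^h]\cdot\nabla_vh$. We put the derivatives of $U^h$ in
$L^{14/5}\supset H^{3/7}$ and those of $h$ in $L^7$. By \eqref{Uh} and
Lemma \ref{hest},
\[
\|(\sigma\nabla)^iU^h\|_{L^{14/5}}\lesssim\epsilon\quad(0\le i\le3),\qquad
\|(\sigma\nabla)^ih\|_{L^7}\lesssim\epsilon\sigma^{1/14}\quad(i\ge1).
\]
The contribution is $\lesssim\epsilon^2\theta^{-13/14}\le\theta^{2.05}$.

(b) The term $\cL[e]\cdot\nabla_vh$ contributes
$\lesssim\epsilon\theta^{-1}\cE_2$.

(c) The terms of $R$ which contain $F^0$ are $O(\theta^\infty)$ for
$|x|\ge\lambda^{0.6}$, and this region contains the support of $V$. For
$|x|\le\lambda^{0.6}$ we use \eqref{local}. In the gain terms we apply
\eqref{young} with the derivatives of $h$ in $L^1_v$, where
$\|(\sigma\nabla)^ih\|_{L^1_v}\lesssim\epsilon\,\mathfrak n$. The loss
term is bounded in the same way. The contribution is
$\lesssim\epsilon\theta^{5/8}\le\theta^{2.1}$.

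(d) The term $\cQ(h,h)$ contributes $\lesssim\epsilon^2$. For the other
terms of $\cQ(h+g,h+g)$ we use Lemma \ref{coll}. In $\cQ(g,g)$ one factor
has at most one derivative. The contribution is
$\lesssim\theta^{-1}(\epsilon+\cE_\infty)\cE_2\lesssim\theta^{0.02}\cE_2$.

(e) In the commutators with $\cL[u]\cdot\nabla_v$, terms with at most one
derivative on $u$ are $\lesssim\theta^{-1}b\,\cE_2$. If two derivatives
fall on $u$, then at most two fall on $g$. H\"older's inequality and the
embedding of $H^{3\delta}_x$ in $L^{2/(1-2\delta)}_x$ give the same
bound. By \eqref{b}, these terms contribute $\lesssim\theta^{0.04}\cE_2$.
If three derivatives fall on $u$, we put $\nabla_vg$ in
$L^\infty_xL^2_v$. By \eqref{Uh}, this contributes
\[
\lesssim\sigma^2\|\nabla^3u\|_{L^2}\,\cE_\infty\lesssim
(\epsilon\theta^{-1/4}+\theta^{-1}\cE_2)\,\cE_\infty\lesssim\theta^{2.06}.
\]

Thus \eqref{en2} gives $\cE_2\lesssim\theta^{2.05}$. In the same way,
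\eqref{eninf}, Lemmas \ref{hest} and \ref{coll}, and \eqref{b} give
\[
\cE_\infty\lesssim\epsilon+\theta^{1.04}
+\theta^{-1}(\epsilon+\cE_\infty)(\theta^{1.04}+\cE_\infty)\lesssim\theta^{1.04}.
\]
In this estimate we keep the terms $\cL[e]\cdot\nabla_vF^0$ and
$\cL[U^h]\cdot\nabla_vF^0$ together as one source in \eqref{point}, so
that only $u$ appears and \eqref{b} applies.

For small $\delta$, both bounds improve \eqref{boot}. By \eqref{cont},
the solution exists and is localized on $[0,T]$, and \eqref{boot} holds
there. The estimate \eqref{sb} for large $P$ follows from \eqref{Vsize},
Lemma \ref{hest}, \eqref{boot} and \eqref{uH2}.

\medskip
\textbf{Step Two} : \textit{The field at the time $T$.}

Apply Lemma \ref{avg} to $g$ multiplied by a cutoff which equals $1$ for
$|v|\le P^2$. The part removed is $O(\theta^\infty)$, because of the
Gaussian factor in $W_2$. By \eqref{geq} and Step One, the right side in
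that lemma is $\lesssim\theta^{2.04}$. Hence
$\|e(T)\|_{H^{1/2-\delta}}\lesssim\theta^{2.04}$, and Bernstein's
inequality gives
\[
\|M(|D|/K)\nabla e(T)\|_{L^\infty}\lesssim K^2\theta^{2.04}\le\theta^{0.04}.
\]
The gradient of $U^0+V$ is bounded. So Lemma \ref{focus} yields
\[
[M(|D|/K)\partial_1B_2](T,0)\ge\tfrac12\theta^{-0.004}.
\]
The kernel of $M(|D|/K)$ is bounded in $L^1$, and its mass outside
$|x|\le\theta^{1/2}$ is $O(\theta^\infty)$. Also
$\|\nabla B(T)\|_{L^\infty}\le\theta^{-C}$. This proves \eqref{sc} for
large $P$.

\medskip
\textbf{Step Three} : \textit{Smallness up to the time $T_0$.}

Take $k=2N+8$, $l=k-4$ and $\bar t=T_0$. Now $\ts^{-1}$ and $e^\kappa$
are $\lesssim1$, and all derivatives of $h$ and $U^h$ are
$\lesssim\epsilon$. Let $\cE$ be the supremum over $[0,t]$ of
$\|g\|_{k,2}+\|e\|_{k,2}+\|g\|_{l,\infty}$. In every product in
$\cS_{k,2}$, one factor is bounded in $L^\infty$, either by
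$\|g\|_{l,\infty}$ or by Sobolev embedding for the field. In
$\cS_{l,\infty}$ both factors are. So Lemmas \ref{coll} and \ref{energy}
give $\cE\lesssim\epsilon+(\epsilon+\cE)^2$ as long as $\cE\le\theta$. If
$\delta$ is small depending on $N$, continuity gives
$\cE\lesssim\epsilon$ on $[0,T_0]$. The weights dominate all polynomial
weights up to powers of $P$. Finally, by \eqref{Vsize},
\[
\|V\|_{H^N}\le\lambda^CP^{-1/2},\qquad
\la x\ra^{1-1/N}|\partial^\alpha V|\le\lambda^CP^{-1/N}.
\]
This proves \eqref{sa} for large $P$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{dense}]
Start with $(F^0,U^0)$ on $[0,T_0]$; for Theorem \ref{main} take the zero
solution. Choose positive numbers $\eta_n\le2^{-n}$, $n\ge1$, with a sum
much smaller than both $\eta$ and
$\eta_0-\sup\la x\ra^3\la v\ra^{20}|F^0|$.

Suppose that a dilute localized solution $(F^{n-1},U^{n-1})$ has been
constructed on $[0,T_{n-1}]$. By the local theory it extends to a time
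$T_n\in(T_{n-1},T_{n-1}+\eta_n)$, chosen so close to $T_{n-1}$ that the
solution moves by at most $\eta_n$ in the norm $\|\cdot\|_*$. Apply
Proposition \ref{step} with the times $T_{n-1}<T_n$, with $N+n$
derivatives, and with $\eta_n$. We obtain $(F^n,U^n)$ on $[0,T_n]$. It is
dilute by \eqref{sb} and the choice of the $\eta_n$.

Let $T=\lim T_n$. By \eqref{sa}, the sequence converges on every
$[0,T_n]$ in all the norms $|||\cdot|||_{N'}$. The limit is a smooth
dilute solution on $[0,T)$. It satisfies the stated smallness and decay
bounds by \eqref{sa} and \eqref{sb}. By \eqref{sc}, there are points
$|x_n|\le\eta_n$ with $|\nabla B^n(T_n,x_n)|\ge2^n$. By \eqref{sa}, the
later steps change this value by at most a constant. This proves
\eqref{blow}.

It remains to prove uniqueness. Let $(\tilde F,\tilde U)$ be another
smooth solution which agrees with $(F,U)$ up to a time $t_0<T$. By
continuity, it is dilute slightly beyond $t_0$. The differences
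$g=\tilde F-F$ and $e=\tilde U-U$ satisfy
\[
(\partial_t+v\cdot\nabla_x+\cL[\tilde U]\cdot\nabla_v)g
=\cQ(\tilde F,g)+\cQ(g,F)-\cL[e]\cdot\nabla_vF .
\]
Repeat the $L^2$ estimate of Lemma \ref{energy} without derivatives and
with the weight $W=\la v\ra^{10}e^{-H}$. The damping
$\la v\ra\la x\ra^{-3}$ again absorbs the collision terms, and
\[
\frac d{dt}\{\|Wg\|_{L^2}^2+\|e\|_{L^2}^2\}\le C\{\|Wg\|_{L^2}^2+\|e\|_{L^2}^2\}.
\]
So the two solutions agree beyond $t_0$, and hence wherever both are
defined. By \eqref{blow}, no smooth solution with these data reaches the
time $T$.
\end{proof}

\end{document}
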